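\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry,amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\I}{\mathsf{i}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ehf}{\mathbb{E}^{\operatorname{h-fl}}}
\newcommand{\Phf}{\mathbb{P}^{\operatorname{h-fl}}}
\newcommand{\Pfl}{\mathbb{P}^{\operatorname{fl}}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp one-point asymptotics for half-flat and flat ASEP}
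\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the asymmetric simple exclusion process with half-flat or flat initial condition and ratio of jump rates $\tau$. We show that, after an explicit shift, the distribution function of the height is within $C(1-\tau)^{-2}t^{-2/3}$ of a marginal of the Airy$_{2\to1}$ process, respectively of the GOE Tracy--Widom law. The bound is uniform in $\tau\in[0,1)$, in time, in the level, and in the position from the transition region to the flat region. It gives the exact leading term of the Kolmogorov distance, a local limit theorem, and convergence for every asymmetry stronger than that of the KPZ equation scaling. We also prove that the series of Ortmann, Quastel and Remenik converges for every $\tau$, which Dimitrov and Murthy had shown for small $\tau$, and we derive exact formulas for both distribution functions.
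\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Preface}
In the \emph{asymmetric simple exclusion process} (ASEP) on $\Z$, each particle jumps to an empty right neighbor at rate $p$ and to an empty left neighbor at rate $q=1-p$. We assume $0\le p<1/2$ and write $\tau=p/q$ and $\gamma=q-p$. The case $\tau=0$ is TASEP. If $\eta_t(x)$ are the occupation variables, the \emph{height function} satisfies $h(0,0)=0$ and $h(t,x)-h(t,x-1)=2\eta_t(x)-1$. Its local minima move up by $2$ at rate $q$, and its local maxima move down by $2$ at rate $p$. The \emph{half-flat} initial condition has particles at $2,4,6,\dots$, and the \emph{flat} one has particles at all even sites.

Ortmann, Quastel and Remenik \cite{OQR} computed the moments of $\tau^{h/2}$ for half-flat ASEP and summed them into a series. Its formal asymptotics give the marginals of the Airy$_{2\to1}$ process of \cite{BFS}. The $k$-th term contains a product over pairs of variables which can be of size $e^{ck^2}$. Dimitrov and Murthy \cite{DM} controlled this product for small $\tau$, and proved the one-point convergence under that restriction. Aggarwal, Corwin and Hegde \cite{ACH} later proved convergence to the KPZ fixed point for every fixed $\tau$ and general initial data; see also the earlier work of Quastel and Sarkar \cite{QS}. Thus the existence of the limit for fixed $\tau$ is known, for half-flat and for flat data. These results give no rate of convergence and do not let $\tau$ tend to $1$ with time.

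Corrections to the limit were studied by Ferrari and Frings \cite{FF}, for TASEP with step and flat data and for ASEP with step data, where Fredholm determinant formulas are available. They found that the first correction is a deterministic shift and that the next one has order $t^{-2/3}$. For flat and half-flat ASEP with $\tau>0$ we know of no earlier rate of convergence.

The goal of this paper is to prove such an expansion for both initial conditions, with an error bound that is uniform in the asymmetry and in the level. Section \ref{S12} contains the exact formulas, Section \ref{S13} the limiting distributions, and Section \ref{S14} the main result.

\subsection{Exact formulas for half-flat and flat ASEP}\label{S12}

\begin{definition}\label{DefASEP}
Fix $t>0$ and put $\delta=1-\tau$ and $\kappa=-\log\tau\ge\delta$. For integers $x\equiv H \pmod 2$ let
\[
P_x(H)=\Phf\big(h(t/\gamma,x)\ge H\big),\qquad P_\infty(H)=\Pfl\big(h(t/\gamma,x)\ge H\big),
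\]
where the superscripts indicate half-flat and flat data. The second probability does not depend on $x$. In the half-flat case $N=(h(t/\gamma,x)+x)/2$ is the number of particles in $(-\infty,x]$ at time $t/\gamma$.

We write $(a)_\infty=\prod_{j\ge0}(1-a\tau^j)$, $(a)_m=\prod_{j=0}^{m-1}(1-a\tau^j)$ and $\theta(a)=(a)_\infty(\tau/a)_\infty$, and set
\[
f(w)=(1+w)^{-x}e^{t/(1+w)} .
\]
For $0<d\le\delta/200$ we let $C_w$ and $C_z$ be the positively oriented circles about $0$ of radii $e^{d}$ and $e^{-2d}$. Indices $i,j$ in products and determinants run over $1,\dots,k$.
\end{definition}

Our starting point is the following moment formula.

\begin{proposition}[{\cite[Theorem 1.3]{OQR}}]\label{PropOQR}
For $\tau\in(0,1)$ and $m\ge0$,
\[
\frac{\Ehf[\tau^{mN}]}{(\tau)_m}=\sum_{k=0}^m\frac1{k!(2\pi\I)^k}\sum_{\substack{n_1,\dots,n_k\ge1\\ n_1+\dots+n_k=m}}\oint_{C_w^k}d\vec w\,F\big(\vec w,(\tau^{n_1}w_1,\dots,\tau^{n_k}w_k)\big),
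\]
where
\[
F(\vec w,\vec z)=\det\Big[\frac1{w_i-z_j}\Big]\prod_i\frac{f(w_i)(-w_i)_\infty}{f(z_i)(-z_i)_\infty}\cdot\frac{\prod_{i<j}(w_iw_j)_\infty\prod_{i\le j}(z_iz_j)_\infty}{\prod_{i,j}(w_iz_j)_\infty}.
\]
\end{proposition}

\begin{remark}\label{RemIndex}
In \cite{OQR}, and hence in \cite{DM}, the formula is printed with $x-1$ in place of $x$ in $f$. In that form it describes the number of particles in $(-\infty,x-1]$. Indeed, $x$ enters the proof of \cite[Proposition 3.2]{OQR} only through the geometric sum
\[
\sum_{x_1<\dots<x_\ell\le x}\ \prod_{i}\xi_i^{x_i-1}=\prod_i\frac{\xi_i^{x}}{\xi_1\cdots\xi_i-1},
\]
which is evaluated there with the exponent $x-1$. For $m=1$, $t=0$, $x=2$ our version gives $\tau$, as it should, and the printed one gives $1$. The shift does not affect the limit theorem, but it matters at our precision.
\end{remark}

For $m\in\Z$ let $X_m=\sum_i(w_i^m-z_i^m)$, and put $W=\prod_i w_i/z_i$. With $c_m=\tau^m/(m(1-\tau^m))$ define
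\begin{equation}\label{DefXi}
\begin{split}
\Xi_0(\vec w,\vec z)&=\exp\Big(-\sum_{m\ge1}c_m\Big[X_mX_{-m}+\tfrac12X_m^2-\tfrac12X_{2m}+(-1)^mX_m\Big]\Big),\\
\Xi(\vec w,\vec z)&=\frac{(\tau W)_\infty}{(\tau)_\infty}\,\Xi_0(\vec w,\vec z).
\end{split}
\end{equation}
For a function $\varphi$ of $W$ let $I_0[\varphi]=\varphi(1)$ and, for $k\ge 1$,
\[
I_k[\varphi]=\frac{(-1)^k}{k!(2\pi\I)^{2k}}\oint_{C_w^k}\!\!d\vec w\oint_{C_z^k}\!\!d\vec z\ \varphi(W)\,\Xi_0\det\Big[\frac1{w_i-z_j}\Big]\prod_i\frac{f(w_i)}{f(z_i)}\Big(\frac1{w_i-z_i}+\frac1{1-w_iz_i}\Big).
\]

\begin{theorem}\label{ThmExact}
Let $\tau\in[0,1)$. The following identities hold, and all three series converge absolutely.
\begin{enumerate}
\item If $\tau>0$ and $\zeta\in\mathbb C\setminus(\{0\}\cup\tau^{\Z})$, then
\[
\Ehf\Big[\frac1{(\zeta\tau^N)_\infty}\Big]=\sum_{k\ge0}I_k\Big[\frac{\theta(\zeta W)}{\theta(\zeta)}\Big].
\]
\item For integers $x\equiv H\pmod 2$,
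\[
P_x(H)=\sum_{k\ge0}I_k\Big[W^{(H+x)/2}\,\frac{(\tau W)_\infty}{(\tau)_\infty}\Big].
\]
\item For $H\in\Z$, with $\vec z^{\,-1}=(z_1^{-1},\dots,z_k^{-1})$,
\[
P_\infty(H)=\sum_{k\ge0}\frac{(-1)^k}{k!(2\pi\I)^k}\oint_{C_z^k}d\vec z\ \Xi(\vec z^{\,-1},\vec z)\det\Big[\frac1{1-z_iz_j}\Big]\prod_i z_i^{-H}e^{-t\frac{1-z_i}{1+z_i}} .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Up to Remark \ref{RemIndex} and the substitution $\zeta\to(1-\tau)\zeta$, the series in (1) agrees term by term with the one in \cite[Theorem 1.5]{DM}. Its convergence for general $\tau$ was left open there. Different formulas for the two distribution functions were found by Lee \cite{Lee}; as explained in \cite{OQR,OQR2}, they have resisted asymptotic analysis. The Pfaffian formula of \cite{OQR2} for flat ASEP computes a transform which does not in general determine the distribution.
\end{remark}

\begin{remark}
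In \cite{DM} the product over pairs is played against the decay of one Cauchy determinant. We use the fact that a second determinant appears after symmetrization. The two together dominate the product for every $\tau$, by an inequality for Coulomb energy. The second determinant is evaluated with Ramanujan's ${}_1\psi_1$ sum and Frobenius' formula. The first of these appears in \cite{TW}, and both were used for determinantal models in \cite{Bor,IS}. The idea that flat formulas come from pairing variables in half-flat ones is from \cite{LC,OQR2}.
\end{remark}

\subsection{The limiting distributions}\label{S13}
Let $\mathcal A_{2\to1}$ be the Airy$_{2\to1}$ process \cite{BFS} and $F_1$ the GOE Tracy--Widom distribution function. For $\alpha,y\in\R$ define
\[
G_\alpha(y)=\PP\Big(2^{-1/3}\mathcal A_{2\to1}(2^{-1/3}\alpha)\le y+\tfrac{\alpha^2}{2}{\bf 1}\{\alpha\le0\}\Big),\qquad G_\infty(y)=F_1(2y).
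\]
We need one formula for each. Let $\phi_0(U)=U^3/6-\alpha U^2/2-yU$. A linear change of variables in \cite[Lemma 1.13(3)]{DM} gives
\begin{equation}\label{G21}
G_\alpha(y)=\sum_{k\ge0}\frac1{k!(2\pi\I)^{2k}}\int d\vec U\int d\vec V\det\Big[\frac1{V_j^2-U_i^2}\Big]\prod_i\frac{2V_i\,e^{\phi_0(U_i)-\phi_0(V_i)}}{U_i-V_i}.
\end{equation}
Here $U_i$ runs upwards along the two rays from $0$ at angles $\pm\pi/4$, and $V_i$ runs upwards along two rays from a negative point at angles $\pm3\pi/4$. By \cite{Sas,FS},
\begin{equation}\label{G1}
F_1(2y)=\det\big(I-\operatorname{Ai}(s+s'+2y)\big)_{L^2(0,\infty)}.
\end{equation}

\subsection{Main result}\label{S14}

\begin{definition}\label{DefScale}
For $\tau,t,x,H$ as in Definition \ref{DefASEP} set
\[
\sigma=\sum_{j\ge1}\frac{\tau^j}{1+\tau^j},\qquad \epsilon=\frac1{(1-\tau)t^{1/3}},\qquad \alpha=\frac{x}{t^{2/3}},\qquad y=\frac{t/2-H-2\sigma}{t^{1/3}}.
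\]
We allow $x=\infty$, which stands for flat data; then $\alpha=\infty$ and $H$ is any integer.
\end{definition}

\begin{theorem}\label{ThmMain}
For every $A>0$ there is a constant $C$, depending only on $A$, such that
\begin{equation}\label{Main}
\big|P_x(H)-G_\alpha(y)\big|\le\frac{C}{(1-\tau)^2\,t^{2/3}}=C\epsilon^2
\end{equation}
for all $\tau\in[0,1)$, all $t>0$, all $x\in\Z\cup\{\infty\}$ with $x\ge-At^{2/3}$, and all $H$ as above.
\end{theorem}

In the next statement $h=h(t/\gamma,x)$. If $\alpha=\infty$, it is the flat height at any site.

\begin{corollary}\label{CorBE}
Under the assumptions of Theorem \ref{ThmMain}, with implied constants depending only on $A$,
\begin{align}
\sup_{r\in\R}\Big|\PP\Big(\frac{t/2-h}{t^{1/3}}\le r\Big)-G_\alpha(r)\Big|&=\frac{2(1+\sigma)\|G_\alpha'\|_\infty}{t^{1/3}}+O(\epsilon^2),\label{BE}\\
\PP(h=H)&=2t^{-1/3}G_\alpha'(y)+O(\epsilon^2),\label{LLT}
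\end{align}
where in \eqref{LLT} $H$ has the parity of $h$. There are $c,C>0$, depending only on $A$, such that the left side of \eqref{BE} lies between $c\epsilon$ and $C\epsilon$ whenever $\epsilon\le c$.
\end{corollary}

\begin{remark}
In particular, the conclusion of \cite[Theorem 1.14]{DM} holds for all $\tau$, at a rate that is optimal in both $t$ and $\tau$. It also holds when $\tau$ depends on $t$, provided $(1-\tau)t^{1/3}\to\infty$. In terms of the unscaled time $T=t/\gamma$ this condition reads $\gamma^4T\to\infty$, and $\gamma^4T\asymp1$ is the scaling of the KPZ equation. Unlike \cite{ACH}, we treat only one-point distributions and only these two initial conditions. We also do not treat $x/t^{2/3}\to-\infty$.
\end{remark}

Since \eqref{Main} is uniform in $\tau$, it passes to the KPZ equation.

\begin{corollary}\label{CorKPZ}
Let $\mathcal Z$ solve $\partial_T\mathcal Z=\frac12\partial_X^2\mathcal Z+\mathcal Z\xi$ with $\mathcal Z(0,\cdot)=1$, where $\xi$ is space-time white noise. There is a constant $C$ such that for all $T>0$
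\[
\sup_{r\in\R}\Big|\PP\Big(\frac{\log\mathcal Z(T,0)+T/24-\log2}{T^{1/3}}\le r\Big)-F_1(2r)\Big|\le CT^{-2/3}.
\]
\end{corollary}

\subsection*{Outline}
Section \ref{S2} proves Theorem \ref{ThmExact}. Section \ref{S3} deduces Theorem \ref{ThmMain} and its corollaries from two propositions. The first, proved in Section \ref{S4}, is an expansion to all orders in $\epsilon$ whose error grows as $y\to-\infty$. The second, proved in Section \ref{S5}, removes this growth. Throughout, $y_-=\max(-y,0)$ and $\alpha_+=\max(\alpha,0)$, and the positive constants $c,C$ may change from line to line.

\section{Prelimit formulas}\label{S2}
We state three lemmas in Section \ref{S21}, use them to prove Theorem \ref{ThmExact} in Section \ref{S22}, and prove them in Section \ref{S23}.

\subsection{Definitions and key lemmas}\label{S21}
Write $w_i=e^{u_i}$ and $z_i=e^{v_i}$ with $|\Im u_i|,|\Im v_i|\le\pi$. For $0<d\le\delta/200$ we call $(\vec u,\vec v)$ \emph{admissible} if
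\[
d\le\Re u_i\le\delta/100\quad\text{and}\quad \Re v_i=-2d\qquad\text{for all } i.
\]
Put $S=\sum_i(u_i-v_i)$ and $s=\Re S=\log|W|$, so that $0\le s\le k\delta/50$. Let
\[
Q=\sum_{m\ge1}c_m\big(X_mX_{-m}+\tfrac12X_m^2\big),\qquad D=\det\Big[\frac1{2\sinh\frac{u_i-v_j}2}\Big]=\det\Big[\frac1{w_i-z_j}\Big]\prod_ie^{(u_i+v_i)/2}.
\]
The first lemma is the main estimate of the paper.

\begin{lemma}\label{LemEnergy}
To every admissible $(\vec u,\vec v)$ one can attach a number $\E\ge0$ such that:
\begin{enumerate}
\item $|D|\le d^{-k}e^{-\E}$;
\item $-\Re Q\le\E/4$ and $s^2\le\delta\E/8$;
\item $\sum_{m\ge1}m^{-1}e^{-m\delta/16}|X_{\pm m}|^2\le4\E$ for either sign;
\item $\E\ge \frac{\pi}{16}\,k_R^2\,d/(R+d)$ for all $R>0$, where $k_R=\#\{i:|\Im v_i|\le R\}$.
\end{enumerate}
\end{lemma}

The second lemma provides uniformity in $\tau$. It is used only in Section \ref{S4}.

\begin{lemma}\label{LemXi}
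There is a universal constant $C$ such that for admissible $(\vec u,\vec v)$
\[
|\Xi\, e^{-\sigma S}|\le(Ck)^k\exp\Big(\frac\E2+\frac C\delta\sum_i\big(|\Im u_i|+|\Im v_i|\big)\Big).
\]
\end{lemma}

The third lemma collects standard facts about the dynamics.

\begin{lemma}\label{LemDyn}
Let $x\equiv H\pmod 2$.
\begin{enumerate}
\item We have $P_\infty(H)\le P_{x+2}(H)\le P_x(H)$. Moreover, $P_x(H)$ is at most the corresponding probability for the step initial height $h(0,x')=|x'|$.
\item For fixed $t$, both $P_x(H)$ and $P_\infty(H)$ extend to analytic functions of $\tau$ in the unit disc, and $P_{x+2n}(H)\to P_\infty(H)$ locally uniformly there as $n\to\infty$.
\end{enumerate}
\end{lemma}

We also record that for $\rho\in(0,1)$ and $s\ge0$
\begin{equation}\label{Poch}
\sum_{j\ge1}\log(1+\rho^je^s)\le\frac{s^2}{2\log(1/\rho)}+C_\rho .
\end{equation}
This follows from $\log(1+e^r)\le\max(r,0)+e^{-|r|}$.

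\subsection{Proof of Theorem \ref{ThmExact}}\label{S22}
In this proof constants may depend on all parameters except $k$. In Steps 1--3 we assume $\tau>0$.

\step1 We first prove convergence. The terms in \eqref{DefXi} that are linear in the $X_m$ sum to $O(k)$. Hence Lemma \ref{LemEnergy}(1),(2) gives $|D\,\Xi_0|\le C^ke^{-3\E/4}$. Part (4) with $R=\pi$ gives $\E\ge ck^2$. The remaining factors in $I_k$ are bounded by $C^k$. Since $s^2/\delta\le\E/8$,
\begin{equation}\label{Conv}
|\varphi(W)|\le C^ke^{s^2/\delta}\quad\text{implies}\quad |I_k[\varphi]|\le C^ke^{-ck^2},
\end{equation}
and this bound holds with absolute values inside the integral. By \eqref{Poch}, it applies to $\theta(\zeta W)$, locally uniformly in $\zeta\neq0$, and to any function dominated by $|W|^n(-\tau|W|)_\infty$ with $n$ fixed.

\step2 We prove (1). For $|\zeta|<1$ let
\[
T_k(\zeta)=\frac1{k!(2\pi\I)^k}\sum_{n_1,\dots,n_k\ge1}\zeta^{n_1+\dots+n_k}\oint_{C_w^k}d\vec w\,F\big(\vec w,(\tau^{n_i}w_i)_i\big).
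\]
The function $F(\vec w,\cdot)$ is analytic on the closed polydisc of radius $e^{-2d}$, which contains the points $(\tau^{n_i}w_i)_i$. So $T_k$ is analytic in the unit disc, and $T_k(\zeta)=O(\zeta^k)$ at $0$.

For $\zeta\notin\{0\}\cup\tau^\Z$ and $1<|X|<1/\tau$, Ramanujan's ${}_1\psi_1$ sum \cite[Section 5.2]{GR} gives
\[
\mathcal K(X):=\sum_{j\in\Z}\frac{\zeta\tau^j}{1-\zeta\tau^j}X^j=\frac{(\tau)_\infty^2\,\theta(\zeta X)}{\theta(\zeta)\theta(X)}.
\]
If $|\zeta|<1$, $w\in C_w$, and $\psi$ is analytic on and inside $C_z$, then checking on monomials shows
\[
\sum_{n\ge1}\zeta^n\psi(\tau^nw)=\frac1{2\pi\I}\oint_{C_z}\frac{dz}{z}\,\mathcal K(w/z)\psi(z).
\]
We apply this in each variable. Because $F$ is antisymmetric in $\vec z$, we obtain
\begin{equation}\label{Tk}
T_k(\zeta)=\frac1{k!^2(2\pi\I)^{2k}}\oint_{C_w^k}d\vec w\oint_{C_z^k}d\vec z\ F(\vec w,\vec z)\det\Big[\frac{\mathcal K(w_i/z_j)}{z_j}\Big].
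\end{equation}
Frobenius' formula \cite{Fro} states that
\[
\det\Big[\frac{\theta(\zeta w_i/z_j)}{\theta(\zeta)\theta(w_i/z_j)}\Big]=\frac{\theta(\zeta W)}{\theta(\zeta)}\cdot\frac{\prod_{i<j}(w_j/z_j)\,\theta(w_i/w_j)\theta(z_j/z_i)}{\prod_{i,j}\theta(w_i/z_j)}.
\]
Write $\theta(a)=(1-a)(\tau a)_\infty(\tau/a)_\infty$ and $\log(\tau a)_\infty=-\sum_mc_ma^m$. The factors $1-a$ form a Cauchy determinant, and so
\[
\det\Big[\frac{\mathcal K(w_i/z_j)}{z_j}\Big]=(-1)^k\,\frac{\theta(\zeta W)}{\theta(\zeta)}\det\Big[\frac1{w_i-z_j}\Big]\exp\Big(-\sum_mc_mX_mX_{-m}\Big).
\]
In $F$ we likewise write $(a)_\infty=(1-a)(\tau a)_\infty$ and use the identity \cite[Lemma 4.1]{DM}
\[
\det\Big[\frac1{w_i-z_j}\Big]\frac{\prod_{i<j}(1-w_iw_j)(1-z_iz_j)}{\prod_{i,j}(1-w_iz_j)}=\det\Big[\frac1{(w_i-z_j)(1-w_iz_j)}\Big].
\]
Since $(1+w)(1-z)=(1-wz)+(w-z)$, this gives
\[
F=\det\Big[\frac1{w_i-z_j}+\frac1{1-w_iz_j}\Big]\prod_i\frac{f(w_i)}{f(z_i)}\exp\Big(-\sum_mc_m\big[\tfrac12X_m^2-\tfrac12X_{2m}+(-1)^mX_m\big]\Big).
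\]
By antisymmetry we may replace the last determinant in the integral by $k!$ times its diagonal product. Then \eqref{Tk} becomes $T_k(\zeta)=I_k[\theta(\zeta W)/\theta(\zeta)]$.

By Step 1, $\sum_kT_k$ converges uniformly on the circle $|\zeta|=\tau^{1/2}$, and hence inside it. By Proposition \ref{PropOQR}, its $m$-th Taylor coefficient is $\Ehf[\tau^{mN}]/(\tau)_m$. As $1/(a)_\infty=\sum_ma^m/(\tau)_m$, this proves (1) on the circle. Both sides of (1) are analytic off $\{0\}\cup\tau^\Z$, so (1) follows.

\step3 We prove (2). Jacobi's triple product and Euler's expansion of $(a)_\infty$ give
\begin{align*}
(\tau)_\infty\theta(\zeta W)&=\sum_{n\in\Z}(-\zeta)^n\tau^{\binom n2}W^n,\\
\frac{(\tau)_\infty\theta(\zeta)}{(\zeta\tau^N)_\infty}&=(\tau)_\infty(-\zeta)^N\tau^{\binom N2}(\tau^{1-N}/\zeta)_\infty=\sum_{n\in\Z}(-\zeta)^n\tau^{\binom n2}(\tau^{N-n+1})_\infty .
\end{align*}
Multiply (1) by $(\tau)_\infty\theta(\zeta)$ and compare Laurent coefficients on $|\zeta|=\tau^{1/2}$. The result is
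\begin{equation}\label{Smoothed}
\Ehf\big[(\tau^{N-n+1})_\infty\big]=\sum_{k\ge0}I_k[W^n]\qquad (n\in\Z).
\end{equation}
Write $(\tau X)_\infty/(\tau)_\infty=\sum_{l\ge0}b_lX^l$. We have $(\tau^{j+1})_\infty=0$ for $j<0$, and $\sum_{j\ge0}(\tau^{j+1})_\infty X^j=(\tau)_\infty/(X)_\infty$. The product of the two generating functions is $1/(1-X)$, so
\[
\sum_{l\ge 0}b_l(\tau^{j-l+1})_\infty={\bf 1}\{j\ge0\}.
\]
Now replace $n$ by $n+l$ in \eqref{Smoothed}, multiply by $b_l$ and sum over $l$. Step 1 justifies the interchange, since $\sum_l|b_l||W|^l=(-\tau|W|)_\infty/(\tau)_\infty$. Taking $n=(H+x)/2$ gives (2).

\step4 We show that the series in (2) and (3) converge uniformly for complex $\tau$ near any $\tau_0\in[0,1)$. By Cauchy's theorem their terms do not depend on $d$. Put $\delta_0=1-\tau_0$ and $d=\delta_0/400$, and apply Lemma \ref{LemEnergy} with $\tau_0$. The configurations in both series are admissible. Since $\tau_0e^{\delta_0/16}<1$,
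\[
\sup_m\, m\,e^{m\delta_0/16}|c_m(\tau)-c_m(\tau_0)|\to0\qquad\text{as }\tau\to\tau_0 .
\]
So by Lemma \ref{LemEnergy}(3), $Q$ changes by at most $\E/8$ when $\tau$ is near $\tau_0$. Also $|\tau|\le e^{-\delta_0/2}$ there, so \eqref{Poch} gives $|(\tau W)_\infty|\le Ce^{s^2/\delta_0}\le Ce^{\E/8}$. Hence $|D\,\Xi|\le C^ke^{-\E/2}\le C^ke^{-ck^2}$.

Both series are therefore analytic in $\tau$ near every point of $[0,1)$. With Lemma \ref{LemDyn}(2), this extends (2) to $\tau=0$.

\step5 We prove (3). By Step 4 and Lemma \ref{LemDyn}(2), it suffices to match Taylor coefficients at $\tau=0$. The coefficient $\Xi^{(l)}$ of $\tau^l$ in $\Xi$ is a Laurent polynomial of degree at most $2l$ in each $w_i$. The coefficient of $\tau^l$ in either series is obtained by replacing $\Xi$ with $\Xi^{(l)}$.

Make this replacement in (2), and let $x\ge H+4l$. Outside $C_w$, the integrand has a single pole in $w_i$, at $1/z_i$. At infinity it is $O(|w_i|^{(H-x)/2+2l-2})=O(|w_i|^{-2})$. So the $w_i$ integral equals minus the residue at $1/z_i$. This sets $w_i=1/z_i$ and produces the factor
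\begin{equation}\label{Residue}
\frac1{z_i}\,z_i^{-(H+x)}\frac{f(1/z_i)}{f(z_i)}=z_i^{-H-1}e^{-t\frac{1-z_i}{1+z_i}}.
\end{equation}
Moreover $\det[1/(z_i^{-1}-z_j)]=\det[1/(1-z_iz_j)]\prod_iz_i$. Thus, for all large $x$, the coefficient of $\tau^l$ in $P_x(H)$ equals that of the series in (3). By Lemma \ref{LemDyn}(2) it converges to that of $P_\infty(H)$ as $x\to\infty$. \qed

\subsection{Proof of the lemmas from Section \ref{S21}}\label{S23}

\begin{proof}[Proof of Lemma \ref{LemEnergy}]
We work on the cylinder $\mathbb C/2\pi\I\Z$, with coordinate $\xi=r+\I\vartheta$. The function $g(\xi)=\log|2\sinh(\xi/2)|$ satisfies $\Delta g=2\pi\delta_0$, where $\delta_0$ is here the Dirac mass. Following Onsager \cite{Ons}, we spread a charge $+1$ uniformly over the circle of radius $d$ about each $u_i$, and a charge $-1$ over the circle of radius $d$ about each $v_i$. Call the resulting signed measure $\rho$. It is supported in $|r|\le\ell:=\delta/32$. Define
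\[
\E=-\frac12\iint g(\xi-\xi')\,\rho(d\xi)\rho(d\xi').
\]
The double average of $g$ over one circle is $\log d$. Over two circles it is at least the value of $g$ at the difference of the centers, because $g$ is subharmonic. Equality holds when the discs are disjoint, as they are for opposite charges. By Cauchy's determinant formula,
\[
\log|D|=\sum_{i<j}\big(g(u_i-u_j)+g(v_i-v_j)\big)-\sum_{i,j}g(u_i-v_j)\le-\E-k\log d .
\]
This is (1).

Since $\rho$ has total mass zero, $\mathcal U=g*\rho$ is bounded and $\nabla\mathcal U$ decays exponentially as $|r|\to\infty$. Integration by parts gives $\|\nabla\mathcal U\|_2^2=4\pi\E$. It also gives $\int\varphi\,d\rho=-\frac1{2\pi}\int\nabla\varphi\cdot\nabla\mathcal U$ for bounded Lipschitz $\varphi$. By Bessel's inequality, if the $\varphi_m$ have pairwise orthogonal gradients in $L^2$, then
\begin{equation}\label{Bessel}
\sum_m\frac{|\int\varphi_m\,d\rho|^2}{\|\nabla\varphi_m\|_2^2}\le\frac\E\pi .
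\end{equation}
The other claims follow from suitable choices of $\varphi_m$. By the mean value property, $X_m=\int e^{m\xi}d\rho$ and $s=\int r\,d\rho$.

For (2), let $Y_m^\pm=(X_m\pm\overline{X_{-m}})/2$. Then $\Re(X_mX_{-m})=|Y_m^+|^2-|Y_m^-|^2$ and $\frac12|X_m|^2\le|Y_m^+|^2+|Y_m^-|^2$. Hence
\[
-\Re Q\le2\sum_mc_m|Y_m^-|^2,\qquad\text{where}\quad Y_m^-=\int\sinh(mr)e^{\I m\vartheta}d\rho .
\]
Take $\varphi_m=\sinh(mr)e^{\I m\vartheta}$ for $|r|\le\ell$, and $\varphi_m=\pm\sinh(m\ell)e^{-m(|r|-\ell)}e^{\I m\vartheta}$ for $\pm r>\ell$. Then $\|\nabla\varphi_m\|_2^2=2\pi m(e^{2m\ell}-1)$. For $\tau>0$, convexity gives
\[
c_m\cdot m(e^{2m\ell}-1)=\frac{e^{2m\ell}-1}{e^{m\kappa}-1}\le\frac{2\ell}\kappa\le\frac1{16},
\]
while $c_m=0$ for $\tau=0$. So \eqref{Bessel} yields $-\Re Q\le\E/4$. Next take $\varphi=\max(-\ell,\min(r,\ell))$. Then $\|\nabla\varphi\|_2^2=4\pi\ell$, so $s^2\le4\ell\E=\delta\E/8$.

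For (3), take $\varphi_m=e^{m(\ell-|r\mp\ell|)}e^{\pm\I m\vartheta}$. It equals $e^{\pm m\xi}$ for $|r|\le\ell$, and $\|\nabla\varphi_m\|_2^2=4\pi me^{2m\ell}$.

For (4), let $\Pi$ be the image in the cylinder of $\{|r+2d|\le d,\ |\vartheta|\le R+d\}$, and take $\varphi=\max(0,1-\operatorname{dist}(\xi,\Pi)/d)$. This function vanishes on the positive charges and equals $1$ on at least $k_R$ of the negative ones. Also $\|\nabla\varphi\|_2^2\le16(R+d)/d$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemXi}]
We may assume $\tau>0$. Put $\lambda_j=\tau^j/(1-\tau^j)\le1/(j\kappa)$ and $L=\sum_{j\ge1}\lambda_j=\sum_mmc_m$. Note that
\begin{equation}\label{cm}
\sigma=-\sum_m(-1)^mmc_m\qquad\text{and}\qquad c_me^{m\kappa/4}\le\frac{Ce^{-m\kappa/2}}{m^2\kappa}.
\end{equation}
By the first identity, $\Xi e^{-\sigma S}=\mathfrak g(S)\,e^{-Q}\prod_ie^{\chi(u_i)-\chi(v_i)}$, where
\begin{align*}
\mathfrak g(S)&=\prod_{j\ge1}\frac{1-\tau^je^S}{1-\tau^j}\,e^{\lambda_jS},\\
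\chi(u)&=\sum_mc_m\Big[\tfrac12(e^{2mu}-1-2mu)-(-1)^m(e^{mu}-1-mu)\Big].
\end{align*}
We have $|\Re(e^\xi-1-\xi)|\le e^{|\Re\xi|}\big((\Re\xi)^2+\min(2,(\Im\xi)^2)\big)$. So for $|\Re u|\le\delta/100$, \eqref{cm} gives
\[
|\Re\chi(u)|\le\frac C\kappa\sum_me^{-m\kappa/2}\Big((\Re u)^2+\min\big(m^{-2},(\Im u)^2\big)\Big)\le C\Big(1+\frac{|\Im u|}\kappa\Big).
\]

To bound $\mathfrak g$, write $S=s+\I\eta$ and $n=\lfloor2s/\kappa\rfloor\le k$. For $j>n$,
\[
|1-\tau^je^S|^2=(1-\tau^je^s)^2\Big(1+\frac{\sin^2(\eta/2)}{\sinh^2((j\kappa-s)/2)}\Big)\le(1-\tau^je^s)^2\Big(1+\frac{4\eta^2}{j^2\kappa^2}\Big).
\]
Also $0<(1-\tau^je^s)/(1-\tau^j)=1-\lambda_j(e^s-1)\le e^{-\lambda_js}$. By the product formula for $\sinh$, the factors with $j>n$ contribute at most $e^{\pi|\eta|/\kappa}$. For $j\le n$ we use $|1-\lambda_j(e^S-1)|\le e^s(1+|S|/(j\kappa))$. These factors contribute at most
\[
e^{sn}\cdot2^{\,n+1+|S|/\kappa}\cdot e^{(s/\kappa)(1+\log k)} .
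\]
Finally, $s/\kappa\le k/50$. By Lemma \ref{LemEnergy}(2), $sn\le2s^2/\kappa\le\E/4$ and $|e^{-Q}|\le e^{\E/4}$. Multiplying these bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemDyn}]
The basic coupling preserves the order of height functions. The half-flat initial height $h_0$ and the flat one $h_0^{\rm fl}$ satisfy $h_0^{\rm fl}(x)\le h_0(x+2)\le h_0(x)\le|x|$. This gives (1).

On the time scale $t/\gamma$ the flip rates are $1/(1-\tau)$ and $\tau/(1-\tau)$. The generator is $\mathcal L=\sum_{x'}\mathcal L_{x'}$, where $\mathcal L_{x'}$ flips the height at $x'$. For complex $\tau$ we have $\|\mathcal L_{x'}\|_{\infty\to\infty}\le K:=2(1+|\tau|)/|1-\tau|$. Suppose $\psi$ depends only on the heights in an interval. Then $\mathcal L_{x'}\psi=0$ unless $x'$ lies in the interval, and the interval of dependence grows only if $x'$ is one of its endpoints.

Take $\psi={\bf 1}\{h(x)\ge H\}$ and expand $\sum_nt^n\mathcal L^n\psi/n!$. Among the terms of $\mathcal L^n\psi$, at most $\binom nj2^j(j+1)^{n-j}$ have exactly $j$ steps at endpoints. Summed over $n$, these contribute at most $(2tK)^je^{tK(j+1)}/j!$, which is summable in $j$. So the series is analytic in $\tau$. For $\tau\in[0,1)$ it equals the probability in question, as one sees by first restricting the dynamics to a finite window. The terms with $j\le x$ involve only initial heights in $[0,2x]$, where $h_0=h_0^{\rm fl}$. This proves (2).
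\end{proof}

\section{Rate of convergence}\label{S3}
From now on we fix $A\ge2$. Constants may depend on $A$, and on other quantities where indicated, but never on $\tau$.

\subsection{Two key propositions}
The first proposition is an expansion to all orders.

\begin{proposition}\label{PropExp}
There are a constant $C_0$ and, for each $\tau\in[0,1)$, functions $g_j^\tau(\alpha,y)$, $j\ge0$, on $[-A,\infty]\times\R$ with the following properties. They are smooth for $\alpha<\infty$, and $g_0^\tau=G_\alpha(y)$, $g_1^\tau=0$. Put
\[
\Gamma=\exp(C_0y_-^{5/2})\ \text{ if }|\alpha|\le A,\qquad \Gamma=\exp(C_0y_-^3)\ \text{ if }A<\alpha\le\infty .
\]
For each $J\ge1$ there is $C_J$ such that for $j\le J$:
\begin{enumerate}
\item $g_j^\tau$ and its partial derivatives of order at most $J+1$ are bounded by $C_J\Gamma$;
\item $|g_j^\tau(\alpha,y)-g_j^\tau(\infty,y)|\le C_Je^{-\alpha^3/4}\Gamma$ for $0\le\alpha<\infty$;
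\item in the notation of Definition \ref{DefScale}, for all $t>0$, $-At^{2/3}\le x\le\infty$ and $H$,
\[
\Big|P_x(H)-\sum_{j=0}^J\epsilon^jg_j^\tau(\alpha,y)\Big|\le C_J\epsilon^{J+1}\Gamma ;
\]
\item $g_2^\tau=\delta^2g_2^0-2\beta(\tau)\,\partial_\alpha G_\alpha(y)$ for $\alpha<\infty$, where $\beta$ is bounded on $[0,1)$.
\end{enumerate}
\end{proposition}

It is important that $C_0$ does not depend on $J$. The second proposition shows that a tail bound suffices to remove $\Gamma$.

\begin{proposition}\label{PropExtra}
Let $K,c_1>0$ and $\tau\in[0,1)$. Suppose that for all $t>0$ and all integers $x\equiv H\pmod 2$ with $x\ge-At^{2/3}$,
\begin{equation}\label{Tail}
P_x(H)\le K\big(\epsilon^2+e^{-c_1y_-^3}\big).
\end{equation}
Then there is $C=C(A,K,c_1)$ such that \eqref{Main} holds for this $\tau$. Moreover, for $\alpha\ge-A$ we have $|g_2^\tau|\le C$ and $G_\alpha(y)\le Ce^{-c_1y_-^3}$, and the first and second partial derivatives of $G_\alpha(y)$ are bounded by $C$.
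\end{proposition}

When $\alpha=\infty$, only derivatives in $y$ are meant in these two statements.

\subsection{Proof of Theorem \ref{ThmMain}}\label{S32}
It suffices to prove \eqref{Tail} with $K,c_1$ independent of $\tau$. By enlarging $K$ we may assume that $\epsilon$ is small, so that $t$ is large. By Lemma \ref{LemDyn}(1) we may assume that $x$ is the least integer $\ge-At^{2/3}$ with the parity of $H$. In particular $|\alpha|\le A$.

\step1 We first treat $\tau=0$. We may assume $y\le-2A^2$, so that $H\ge t/2\ge2|x|$. Put $m=(H-x)/2$ and $n=(H+x)/2$. By Lemma \ref{LemDyn}(1), $P_x(H)\le\PP(L_{m,n}\le t)$, where $L_{m,n}$ is the last passage time of an $m\times n$ array of independent mean one exponential weights. This variable has the law of the largest eigenvalue of the $m\times n$ Laguerre unitary ensemble \cite[Proposition 1.4]{Joh}. By \cite[Theorem 2]{LR},
\[
\PP\big(L_{m,n}\le(1-r)(\sqrt m+\sqrt n)^2\big)\le Ce^{-cmnr^3}\qquad(0<r\le1).
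\]
Here $mn\ge ct^2$ and $(\sqrt m+\sqrt n)^2\ge2H-x^2/H\ge t+y_-t^{1/3}$. So we may take $r=c\min(1,y_-t^{-2/3})$, and we get $P_x(H)\le C\exp(-c\min(t^2,y_-^3))$. This proves \eqref{Tail} for $\tau=0$.

\step2 By Step 1 and Proposition \ref{PropExtra}, $g_2^0$ and $\partial_\alpha G_\alpha$ are bounded, and $G_\alpha(y)\le Ce^{-c_1y_-^3}$. By Proposition \ref{PropExp}(4), $g_2^\tau$ is then bounded uniformly in $\tau$. Since $|\alpha|\le A$, Proposition \ref{PropExp}(3) with $J=2$ gives, for every $\tau$,
\[
P_x(H)\le Ce^{-c_1y_-^3}+C\epsilon^2+C\epsilon^3\exp(C_0y_-^{5/2}).
\]
This implies \eqref{Tail} when $y\ge-Y$, where $Y=(C_0^{-1}\log(1/\epsilon))^{2/5}$. If $y<-Y$, choose $H'\le H$ of the same parity whose rescaled value lies in $[-Y,-Y+2]$. Since $Y^3$ has order $(\log(1/\epsilon))^{6/5}$,
\[
P_x(H)\le P_x(H')\le Ce^{-c_1(Y-2)^3}+C\epsilon^2\le C\epsilon^2 .
\]
So \eqref{Tail} holds uniformly in $\tau$, and Proposition \ref{PropExtra} completes the proof. \qed

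\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{CorBE}]
By Section \ref{S32} and Proposition \ref{PropExtra}, $G_\alpha'$ and $G_\alpha''$ are bounded uniformly in $\alpha\in[-A,\infty]$. Also $\frac1{2\delta}\le1+\sigma\le\frac1\delta$. Applying \eqref{Main} at $H$ and $H+2$ gives \eqref{LLT}.

Given $r$, let $H=t/2-rt^{1/3}+\vartheta$, with $\vartheta\in[0,2)$, be an integer with the parity of $h$. Then
\begin{equation}\label{CDF}
\PP\Big(\frac{t/2-h}{t^{1/3}}\le r\Big)=P_x(H)=G_\alpha\Big(r-\frac{2\sigma+\vartheta}{t^{1/3}}\Big)+O(\epsilon^2).
\end{equation}
The right side is $G_\alpha(r)-(2\sigma+\vartheta)t^{-1/3}G_\alpha'(r)+O(\epsilon^2)$. Within distance $2t^{-1/3}$ of any point there are values of $r$ with $\vartheta$ arbitrarily close to $2$. This proves \eqref{BE}.

Finally, Lemma \ref{LemDyn}(1) and \eqref{Main} imply $G_\alpha\ge G_\infty$, while $G_\alpha(y)\le Ce^{-c_1y_-^3}$. Hence $\|G_\alpha'\|_\infty\ge c$, and the last claim follows from \eqref{BE}.
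\end{proof}

\begin{proof}[Proof of Corollary \ref{CorKPZ}]
We use the theorem of Bertini and Giacomin \cite{BG}, in the normalization of \cite{ACQ}. For flat ASEP it states that, as $\gamma\to0$,
\[
-\tfrac\kappa2h(\gamma^{-4}T,0)+(1-2\sqrt{pq})\gamma^{-4}T\ \Longrightarrow\ \log\mathcal Z(T,0).
\]
Here $\kappa/2=\gamma+\gamma^3/3+O(\gamma^5)$ and $1-2\sqrt{pq}=\gamma^2/2+\gamma^4/8+O(\gamma^6)$. So with $t=\gamma^{-3}T$, the variable $t^{-1/3}(t/2-h)$ converges in law to $T^{-1/3}(\log\mathcal Z(T,0)+T/24)$. Moreover $\epsilon\to\frac12T^{-1/3}$, and $\kappa\sigma\to\log2$ gives $2\sigma t^{-1/3}\to T^{-1/3}\log2$. Now let $\gamma\to0$ in \eqref{CDF}.
\end{proof}

\section{Asymptotic analysis: Part I}\label{S4}
In this section we prove Proposition \ref{PropExp}.

\subsection{Change of variables}
Put $\varrho=t^{-1/3}=\delta\epsilon$. Take $b\ge2A+2$, and let $a=2b+2\alpha_+$, or $a=2b$ if $\alpha=\infty$. Let $\Omega$ be the disjoint union of two sets of pairs $(U,V)$, each carrying a complex measure $\nu$:
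\begin{itemize}
\item the \emph{bound} pairs, with $V\in-b+\I\R$, $U=-V$ and $d\nu=dV/(2\pi\I)$;
\item the \emph{free} pairs, with $U\in a+\I\R$, $V\in-b+\I\R$ and $d\nu=dU\,dV/(2\pi\I)^2$.
\end{itemize}
If $\alpha=\infty$ we omit the free pairs. Define
\[
\phi_\varrho(U)=\frac{\varrho U-\tanh(\varrho U)}{2\varrho^3}-\frac{\alpha}{\varrho^2}\log\cosh(\varrho U)-yU .
\]
For a bound pair, the terms with $\alpha$ cancel in $\phi_\varrho(U)-\phi_\varrho(V)$, and we drop them. For a point of $\Omega^k$ put $u_i=2\varrho U_i$, $v_i=2\varrho V_i$ and
\begin{align*}
\Phi_k^\epsilon={}&\Xi\,e^{-\sigma S}\det\Big[\frac\varrho{\sinh\varrho(U_i-V_j)}\Big]\prod_ie^{\phi_\varrho(U_i)-\phi_\varrho(V_i)}\\
&\times\prod_{i\text{ free}}\Big(\frac\varrho{\sinh\varrho(U_i-V_i)}-\frac\varrho{\sinh\varrho(U_i+V_i)}\Big).
\end{align*}
We set $\Phi_k^\epsilon=0$ if some $|\Im u_i|$ or $|\Im v_i|$ exceeds $\pi$. The pointwise limit as $\epsilon\to0$, with $\tau,\alpha,y$ fixed, is
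\[
\Phi_k^0=\det\Big[\frac1{U_i-V_j}\Big]\prod_ie^{\phi_0(U_i)-\phi_0(V_i)}\prod_{i\text{ free}}\frac{2V_i}{U_i^2-V_i^2}.
\]

If $a\epsilon\le1/200$, then
\begin{equation}\label{Scaled}
P_x(H)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int_{\Omega^k}\Phi_k^\epsilon\,d\nu^{\otimes k}.
\end{equation}
To see this, use Theorem \ref{ThmExact}(2) with $d=\varrho b$, and expand each $w_i$ contour to the radius $e^{2\varrho a}\le e^{\delta/100}$. The only pole crossed is $w_i=1/z_i$. As in \eqref{Residue}, it produces the bound pairs. Then substitute $w_i=e^{u_i}$ and $z_i=e^{v_i}$, and note that
\[
w^{(H+x)/2}f(w)\,e^{\sigma u}=2^{-x}e^{t/2}e^{\phi_\varrho(U)} .
\]
For $x=\infty$, \eqref{Scaled} is Theorem \ref{ThmExact}(3). All configurations that contribute to \eqref{Scaled} are admissible with $d=\varrho b$.

\subsection{Preliminary estimates}\label{S42}
The two lemmas below are proved in Section \ref{S44}. Their constants depend only on $A$. Let $\Lambda=\sum_i(|U_i|+|V_i|)\ge k$.

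\begin{lemma}\label{LemMaj}
If $0\le\epsilon\le1/(200a)$, then $|\Phi_k^\epsilon|\le M_k$, where
\[
M_k=(Ck)^ke^{-c\min(k^2,\,bk^{5/3})}\prod_ie^{Cb^3+3by_--c(\Im U_i)^2-c(\Im V_i)^2}\prod_{i\text{ free}}e^{2\alpha_+y_--\alpha_+^3/2}.
\]
\end{lemma}

\begin{lemma}\label{LemRatio}
There is $c_*>0$ such that $\Phi_k^\epsilon=\Phi_k^0e^{\mathcal R(\epsilon)}$ for $0\le\epsilon\le c_*\Lambda^{-3}$. The function $\mathcal R$ is analytic in the disc $|\epsilon|\le c_*\Lambda^{-3}$, where $|\mathcal R(\epsilon)|\le C|\epsilon|^2\Lambda^5$. This bound persists if $\alpha$ is moved by at most $1$ in the complex plane.

The Taylor coefficients of $\mathcal R$ are polynomials in $\alpha,\vec U,\vec V$. The coefficient of $\epsilon^2$ is $\delta^2r_2+\beta(\tau)\sum_i(U_i^2-V_i^2)$, where $r_2$ does not depend on $\tau$, $\beta$ is bounded, and $\beta(0)=0$.
\end{lemma}

\subsection{Proof of Proposition \ref{PropExp}}
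We take $b=2A+2$ if $|\alpha|\le A$, and $b=2A+2+y_-^{1/2}$ otherwise.

\step1 We claim that, for a suitable $C_0$,
\begin{equation}\label{SumM}
\sum_{k\ge0}\frac1{k!}\int_{\Omega^k}M_k\,e^\Lambda\,|d\nu|^{\otimes k}\le C\Gamma,
\end{equation}
and that the configurations with at least one free pair contribute at most $Ce^{-\alpha_+^3/4}\Gamma$.

The integral factorizes over pairs. Put $\Theta=C(1+y_-)$ if $|\alpha|\le A$, and $\Theta=Cb^3$ otherwise. Then a bound pair contributes at most $e^\Theta$, and a free pair at most $e^{\Theta-\alpha_+^3/4}$. For $\alpha>A$ this uses $2\alpha(y_-+1)-\alpha^3/4\le C(1+y_-^{3/2})$. Both claims now follow from $k^k\le e^kk!$ and
\[
\sum_{k\ge0}C^ke^{\Theta k-c\min(k^2,\,bk^{5/3})}\le\exp\big(C\Theta^2+C\Theta^{5/2}b^{-3/2}\big).
\]
Indeed, the exponent is $O(1+y_-^{5/2})$ in the first case and $O(b^6)=O(1+y_-^3)$ in the second.

\step2 Let $e_j$ be the coefficient of $\epsilon^j$ in $e^{\mathcal R(\epsilon)}$. Then $e_0=1$ and $e_1=0$. By Cauchy's estimates, $e_j$ and its $\alpha$-derivatives are bounded by $C_j\Lambda^{3j}$. Define
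\[
g_j^\tau(\alpha,y)=\sum_{k\ge0}\frac{(-1)^k}{k!}\int_{\Omega^k}e_j\Phi_k^0\,d\nu^{\otimes k}.
\]
By Cauchy's theorem the integrals do not depend on $a$ and $b$, as long as $a>\max(b,\alpha_+)$ and $b>A$; for $\alpha=\infty$ only the second condition is needed. So we may differentiate in $\alpha$ and $y$ with the contours held fixed. Each derivative inserts a factor bounded by a power of $\Lambda$. Since $\Lambda^n\le n!\,e^\Lambda$, \eqref{SumM} gives (1), with $C_0$ independent of $J$.

The configurations with no free pair contribute exactly $g_j^\tau(\infty,y)$, so Step 1 also gives (2). Part (4) follows from Lemma \ref{LemRatio}, since $\partial_\alpha\Phi_k^0=-\frac12\sum_i(U_i^2-V_i^2)\Phi_k^0$.

\step3 We identify $g_0^\tau$. For $\alpha<\infty$, take $b>\max(A,\alpha_++1)$ and move the free $U_i$ lines to an abscissa in $(\alpha_+,b)$. The residues at $U_i=-V_i$ cancel the bound pairs. After symmetrizing in $\vec V$, the $k$-th integrand, including the sign, is
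\[
\frac1{k!^2}\det\Big[\frac1{U_i-V_j}\Big]\det\Big[\frac{2V_j}{V_j^2-U_i^2}\Big]\prod_ie^{\phi_0(U_i)-\phi_0(V_i)}.
\]
This is also the symmetrization of the integrand in \eqref{G21}. The vertical lines can be deformed to the rays in \eqref{G21}, keeping $-V_j$ to the right of the $U$ contour, so $g_0^\tau=G_\alpha(y)$.

For $\alpha=\infty$ we have $\Phi_k^0=\det[1/(U_i+U_j)]\prod_ie^{U_i^3/3-2yU_i}$. Writing $1/(U_i+U_j)=\int_0^\infty e^{-s(U_i+U_j)}ds$ turns the series into the Fredholm expansion of \eqref{G1}.

\step4 We prove (3). If $a\epsilon\le1/200$, then
\[
\Big|\Phi_k^\epsilon-\sum_{j=0}^J\epsilon^je_j\Phi_k^0\Big|\le C_J(\epsilon\Lambda^3)^{J+1}M_k .
\]
When $\epsilon\Lambda^3\le c_*/2$, this is Cauchy's bound on the Taylor remainder. Otherwise each term on the left obeys the bound separately, by Lemma \ref{LemMaj}. Now \eqref{Scaled} and \eqref{SumM} give (3).

It remains to consider $a\epsilon>1/200$. Suppose first that $b\epsilon>1/800$. By (1), the left side of (3) is at most $C_J(b\epsilon)^{J+1}\Gamma$. We absorb $b^{J+1}$ by increasing $C_0$ by $1$.

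Otherwise $b\epsilon\le1/800$ and $1/(800\epsilon)<\alpha<\infty$. Choose $x_1\le x$ of the same parity such that $\alpha_1=x_1t^{-2/3}$ lies between $1/(1600\epsilon)$ and $1/(800\epsilon)$. We have already proved (3) for $x_1$ and for $\infty$, and $P_\infty(H)\le P_x(H)\le P_{x_1}(H)$. By (2), both $g_j^\tau(\alpha,y)$ and $g_j^\tau(\alpha_1,y)$ are within $C_J\epsilon^{J+1}\Gamma$ of $g_j^\tau(\infty,y)$. So (3) holds for $x$. \qed

\subsection{Proof of the lemmas from Section \ref{S42}}\label{S44}

\begin{proof}[Proof of Lemma \ref{LemMaj}]
It suffices to treat $\epsilon>0$. Write $\varrho U=r+\I\vartheta$ and $\lambda=\sin^2\vartheta/\cosh^2r$. Then $|\cosh\varrho U|^2=(1-\lambda)\cosh^2r$ and $\Re\tanh\varrho U=\tanh(r)/(1-\lambda)$. Hence
\[
\Re\phi_\varrho(U)=\phi_\varrho(\Re U)-\frac{\tanh r}{2\varrho^3}\cdot\frac\lambda{1-\lambda}+\frac\alpha{2\varrho^2}\log\frac1{1-\lambda},
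\]
and the same formula holds for $V$. On our contours $|r|\le1/200$ and $|\vartheta|\le\pi/2$. Therefore $|\tanh r|\ge0.99|r|$ and $\lambda\ge\vartheta^2/3$. Also $0\le\log\frac1{1-\lambda}\le\frac\lambda{1-\lambda}$, $\alpha\le a/2$ and $-\alpha\le b/2$. For a free pair it follows that
\[
\Re\big(\phi_\varrho(U)-\phi_\varrho(V)\big)\le\phi_\varrho(a)-\phi_\varrho(-b)-\frac b{13}\big((\Im U)^2+(\Im V)^2\big).
\]
Next we use $|r-\tanh r|\le|r|^3/3$ and $0.49r^2\le\log\cosh r\le r^2/2$. For $\alpha\ge0$ they give
\[
\phi_\varrho(a)-\phi_\varrho(-b)\le\frac{a^3+b^3}6-\alpha\Big(0.49a^2-\frac{b^2}2\Big)+(a+b)y_-\le Cb^3-\frac{\alpha^3}2+(3b+2\alpha)y_- .
\]
For $\alpha<0$ the left side is at most $Cb^3+3by_-$. For a bound pair the same estimates hold with $\alpha=0$ and with $b$ in place of $a$. Each factor in the last product in $\Phi_k^\epsilon$ is at most $2/b$ in modulus, because $|\sinh\xi|\ge|\Re\xi|$.

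The determinant in $\Phi_k^\epsilon$ equals $(2\varrho)^kD$, and $d=\varrho b$. By Lemmas \ref{LemEnergy}(1) and \ref{LemXi},
\[
\big|(2\varrho)^kD\,\Xi\,e^{-\sigma S}\big|\le(Ck)^k\exp\Big(-\frac\E2+C\epsilon\sum_i\big(|\Im U_i|+|\Im V_i|\big)\Big).
\]
The linear terms are absorbed by the Gaussian decay.

Finally, suppose that at least half of the $V_i$ satisfy $|\Im V_i|\le k^{1/3}$. Then Lemma \ref{LemEnergy}(4) gives $\E\ge ck^2b/(k^{1/3}+b)$. Otherwise $b\sum_i(\Im V_i)^2\ge bk^{5/3}/2$. In both cases
\[
\frac\E2+\frac b{26}\sum_i(\Im V_i)^2\ge c\min(k^2,bk^{5/3}),
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemRatio}]
We first consider the factors other than $\Xi e^{-\sigma S}$. They depend on $\tau$ and $\epsilon$ only through $\varrho=\delta\epsilon$. Taylor expansion gives
\[
\phi_\varrho(U)-\phi_0(U)=O\big(|\varrho|^2(|U|^5+|\alpha||U|^4)\big).
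\]
The term with $\alpha$ occurs only for free pairs, and if there is a free pair then $|\alpha|\le a\le\Lambda$. By Cauchy's formula, the ratio of the two determinants is a product of at most $2k^2$ factors $(\sinh(\xi)/\xi)^{\pm1}$ with $|\xi|\le|\varrho|\Lambda$. For a free pair,
\[
\frac\varrho{\sinh\varrho(U-V)}-\frac\varrho{\sinh\varrho(U+V)}=\frac{2\varrho\cosh(\varrho U)\sinh(\varrho V)}{\sinh\varrho(U-V)\,\sinh\varrho(U+V)},
\]
and the ratio of this to its limit is $\exp(O(|\varrho|^2\Lambda^2))$. Since $k\le\Lambda$, these factors contribute an analytic function of size $O(|\varrho|^2\Lambda^5)$ to $\mathcal R$.

Next let $\Lambda_0=\sum_i(|u_i|+|v_i|)=2\delta|\epsilon|\Lambda$. This is at most $\delta/8$ if $c_*$ is small. Then
\[
\log\Xi=-\sum_mc_m\Big[e^{mS}-1+X_mX_{-m}+\tfrac12X_m^2-\tfrac12X_{2m}+(-1)^mX_m\Big].
\]
Let $S_2=\sum_i(u_i^2-v_i^2)$, so that $X_m=mS+m^2S_2/2+\cdots$. As a power series in $(\vec u,\vec v)$, the bracket has linear part $(-1)^mmS$. Its quadratic part is $-m^2(1-(-1)^m/2)S_2$, as the terms in $S^2$ cancel. The sum of its terms of degree at least two is bounded by $Cm^2\Lambda_0^2e^{2m\Lambda_0}$.

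By \eqref{cm}, the linear part of $\log\Xi$ is $\sigma S$, and
\[
|\log\Xi-\sigma S|\le C\Lambda_0^2/\delta^2\le C|\epsilon|^2\Lambda^2 .
\]
The coefficient of $\epsilon^2$ in $\log\Xi$ is $\beta\sum_i(U_i^2-V_i^2)$, with $\beta=\delta^2\sum_mm^2c_m(4-2(-1)^m)$. This is bounded, again by \eqref{cm}.
\end{proof}

\section{Asymptotic analysis: Part II}\label{S5}
In this section we prove Proposition \ref{PropExtra}. The idea is that the truncated expansion is a polynomial in $\epsilon$ which must be small wherever the probability it approximates is small. This forces its coefficients to be small.

\subsection{Preliminary results}

\begin{lemma}\label{LemInterp}
Let $0<\eta\le1/(J+1)$. Let $\psi$ be smooth on the square $[\alpha,\alpha+1]\times[y-1,y]$, with partial derivatives of order $J+1$ bounded by $B_1$. Suppose that $|\psi|\le B_0$ at those points of the square which lie in a product of two doubly infinite arithmetic progressions with steps at most $\eta$. Then
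\[
|\psi(\alpha,y)|\le C_J(B_0+\eta^{J+1}B_1).
\]
If both steps equal $\eta$, then each partial derivative of order $n\le J$ at $(\alpha,y)$ is bounded by $C_J\eta^{-n}(B_0+\eta^{J+1}B_1)$.
\end{lemma}

\begin{proof}
Consider the $(J+1)\times(J+1)$ block of lattice points in the square that is nearest to $(\alpha,y)$. On this block, the Taylor polynomial of $\psi$ of degree $J$ at $(\alpha,y)$ is bounded by $B_0+C_J\eta^{J+1}B_1$. Now apply Lagrange's interpolation formula in each variable.
\end{proof}

\subsection{Proof of Proposition \ref{PropExtra}}
Fix $J\ge2$ with $c_1(J-1)\ge4C_0$. Constants may now depend on $A,K,c_1$. For $y\in\R$ put
\[
\epsilon_1=\epsilon_1(y)=\frac{e^{-c_1y_-^3/2}}{2J+2},\qquad\Gamma_1=e^{2C_0y_-^3}.
\]
Then $\epsilon_1^{J-1}\Gamma_1\le1$. On the square $[\alpha,\alpha+1]\times[y-1,y]$ we have $\Gamma\le C\Gamma_1$.

\step1 We claim that for $\alpha\in[-A,\infty]$ and $0\le j\le J$,
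\begin{equation}\label{Coef}
|g_j^\tau(\alpha,y)|\le C\epsilon_1^{2-j}.
\end{equation}
By Proposition \ref{PropExp}(2) we may assume $\alpha<\infty$. Let $0<\epsilon'\le\epsilon_1$, and consider ASEP with the same $\tau$ and with $t'=(\delta\epsilon')^{-3}$ in place of $t$. The rescaled values of the pairs $(x,H)\in(2\Z)^2$ form a product of two progressions with steps at most $2\epsilon_1$. At such points in the square, \eqref{Tail} and Proposition \ref{PropExp}(3) show that $\psi=\sum_{j\le J}(\epsilon')^jg_j^\tau$ satisfies
\[
|\psi|\le C\epsilon_1^2+C\epsilon_1^{J+1}\Gamma_1\le C\epsilon_1^2 .
\]
By Proposition \ref{PropExp}(1) and Lemma \ref{LemInterp}, the same bound holds at $(\alpha,y)$. So the polynomial $\epsilon'\mapsto\sum_{j\le J}(\epsilon')^jg_j^\tau(\alpha,y)$ is bounded by $C\epsilon_1^2$ on $(0,\epsilon_1]$. All norms on polynomials of degree $J$ are equivalent, so \eqref{Coef} follows.

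\step2 The cases $j=0$ and $j=2$ of \eqref{Coef} are the claimed bounds on $G_\alpha$ and $g_2^\tau$. In particular $G\le C\epsilon_1^2$ on the whole square. Lemma \ref{LemInterp} with $\eta=\epsilon_1$ then bounds the derivatives of $G$ of order $n\le2$ by $C\epsilon_1^{2-n}\le C$. For $\alpha=\infty$ the same argument applies in the single variable $y$.

It remains to prove \eqref{Main}. If $\epsilon\le\epsilon_1$, then Proposition \ref{PropExp}(3), $g_1^\tau=0$ and \eqref{Coef} give
\[
|P_x(H)-G_\alpha(y)|\le C\sum_{j=2}^J\epsilon^j\epsilon_1^{2-j}+C\epsilon^2\epsilon_1^{J-1}\Gamma_1\le C\epsilon^2 .
\]
If $\epsilon>\epsilon_1$, then $G_\alpha(y)\le C\epsilon_1^2\le C\epsilon^2$. Also $P_x(H)\le C\epsilon^2$ by \eqref{Tail}, which extends to $x=\infty$ by Lemma \ref{LemDyn}(1). \qed

\end{document}
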